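\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{pickquestion*}{Pick question}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Mult}{\operatorname{Mult}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

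\title[Pick interpolation on the polydisc]{Pick interpolation in critical Dirichlet-type spaces on the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the space on the polydisc with reproducing kernel $\prod_j (1-z_j\overline{w_j})^{-a_j}$ in the critical case $\sum_j a_j=1$. This is not a complete Pick space. We prove that Pick's theorem nevertheless holds up to a constant, and that every function in the space is a quotient of two multipliers. Both statements fail as soon as $\sum_j a_j>1$. We also characterize the interpolating sequences. The main tool is a factorization theorem for Carleson measures.
\end{abstract}

\maketitle

\section{Introduction}

Let $a=(a_1,\dots,a_d)$ be a tuple of positive numbers and put $|a|=a_1+\dots+a_d$. The Dirichlet-type space $\cH_a$ is the Hilbert space of holomorphic functions on the polydisc $\D^d$ with reproducing kernel
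\[
  K(z,w)=\prod_{j=1}^d \frac{1}{(1-z_j\overline{w_j})^{a_j}}.
\]
We denote its multiplier algebra by $\Mult(\cH_a)$. For $d=1$, we obtain the weighted Dirichlet spaces if $a<1$, the Hardy space $H^2$ if $a=1$, and the weighted Bergman spaces if $a>1$. In the first two cases $K$ is a complete Pick kernel, and much of the function theory of these spaces rests on this fact; see \cite{AM02}. In particular, there is a multiplier of norm at most one that takes the values $\beta_1,\dots,\beta_n$ at the points $\lambda_1,\dots,\lambda_n$ precisely when the Pick matrix
\begin{equation}\label{eqn:pick}
  \big[(1-\beta_i\overline{\beta_j})K(\lambda_i,\lambda_j)\big]_{i,j=1}^n
\end{equation}
is positive semi-definite.

From now on, let $d\ge2$. Then $K$ is never a complete Pick kernel, and this cannot be repaired by passing to an equivalent rotation invariant norm; see Remark \ref{rem:notpick}. However, many applications of Pick's theorem can tolerate the loss of a constant. This leads to the following problem.

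\begin{pickquestion*}
For which $a$ is there a constant $C$ such that positivity of \eqref{eqn:pick} always yields an interpolating multiplier of norm at most $C$?
\end{pickquestion*}

The restriction of $\cH_a$ to the diagonal is the space on $\D$ with kernel $(1-z\overline w)^{-|a|}$. It follows that $|a|\le1$ is necessary; see Proposition \ref{prop:sharp}. We call $\cH_a$ \emph{critical} if $|a|=1$. The critical spaces restrict to $H^2$ on the diagonal, and they occupy the place on the polydisc that the Drury--Arveson space occupies on the ball. The basic example, with $a_j=1/d$ for all $j$, has the equivalent norm
\[
  \Big(\sum_{n\in\mathbb N_0^d}\ \prod_{j=1}^d (n_j+1)^{1-1/d}\,|\widehat f(n)|^2\Big)^{1/2}.
\]
Our first result answers the Pick question for all critical spaces.

\begin{theorem}\label{thm:pick_intro}
Let $|a|=1$. There is a constant $C$, depending only on $a$, with the following property. Whenever the matrix \eqref{eqn:pick} is positive semi-definite, there exists $\varphi\in\Mult(\cH_a)$ with $\|\varphi\|_{\Mult(\cH_a)}\le C$ and $\varphi(\lambda_i)=\beta_i$ for all $i$.
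\end{theorem}

We will prove a tangential version, Theorem \ref{thm:tangential}, which also contains a Toeplitz corona theorem. The range $|a|<1$ is easier, and we only comment on it in Remark \ref{rem:subcritical}.

Theorem \ref{thm:pick_intro} comes from a substitute for the inner/outer factorization. In a normalized complete Pick space, every function is a quotient of two multipliers by a theorem of Aleman, Hartz, M\textsuperscript{c}Carthy and Richter \cite{AHMR17}. Jury and Martin \cite{JM19} showed that every vector-valued function in such a space is the product of a contractive column multiplier and a scalar cyclic function of the same norm. Nothing of the kind holds in $H^2(\D^d)$, where Rudin \cite{Rudin69} found non-zero functions whose zero sets are uniqueness sets for $H^\infty(\D^d)$. We write $\cH_a(\ell^2)$ for the $\ell^2$-valued version of $\cH_a$. A \emph{column multiplier} is a multiplier from $\cH_a$ into $\cH_a(\ell^2)$.

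\begin{theorem}\label{thm:fact_intro}
Let $|a|=1$. Every non-zero $F\in\cH_a(\ell^2)$ can be written as $F=\Phi W$, where
\begin{enumerate}[label=\normalfont{(\roman*)}]
\item $\Phi$ is a column multiplier whose norm is bounded by a constant depending only on $a$;
\item $W\in\cH_a$ satisfies $\|W\|\le2\|F\|$, $\Re W>0$ and $1/W\in\Mult(\cH_a)$.
\end{enumerate}
\end{theorem}

We list some consequences. For the Dirichlet space on the disc, part (b) goes back to Richter and Shields \cite{RS88}. For complete Pick spaces, part (c) is obtained by combining \cite{JM19} with a theorem of Hartz \cite{Hartz23}.

\begin{corollary}\label{cor:intro}
Let $|a|=1$.
\begin{enumerate}[label=\normalfont{(\alph*)}]
\item Every function in $\cH_a$ is a quotient of two multipliers with a zero-free denominator. Thus $\cH_a$ and $\Mult(\cH_a)$ have the same zero divisors, and finite unions of zero sets are zero sets.
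\item Every closed multiplier invariant subspace is generated by the multipliers that it contains. Any two non-zero subspaces of this kind have non-zero intersection.
\item If $h=\sum_n f_ng_n$, where $(f_n),(g_n)\in\cH_a(\ell^2)$, then $h=fg$ for some $f,g\in\cH_a$ with $\|f\|\|g\|\le C\|(f_n)\|\|(g_n)\|$.
\end{enumerate}
\end{corollary}

A sequence $\{\lambda_n\}$ in $\D^d$ is \emph{interpolating} if every bounded sequence of values on it is attained by a multiplier. In complete Pick spaces, such sequences are characterized by weak separation and the Carleson measure condition \cite{AHMR19}. For $H^\infty(\D^d)$, Berndtsson, Chang and Lin \cite{BCL87} showed that these two conditions are not sufficient. Arcozzi, Mozolyako, Perfekt and Sarfatti \cite{AMPS} raised the problem for the Dirichlet space of the bidisc, and pointed to the absence of the Pick property as the obstacle. That space corresponds to the limit $a\to0$. We solve the same problem at the other end of the range $|a|\le1$.

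\begin{theorem}\label{thm:IS_intro}
Let $|a|=1$. A sequence $\{\lambda_n\}$ in $\D^d$ is interpolating for $\Mult(\cH_a)$ if and only if
\[
  \sup_{n\ne m}\frac{|K(\lambda_n,\lambda_m)|^2}{K(\lambda_n,\lambda_n)K(\lambda_m,\lambda_m)}<1
  \quad\text{and}\quad
  \sup_{\|f\|\le1}\ \sum_n\frac{|f(\lambda_n)|^2}{K(\lambda_n,\lambda_n)}<\infty .
\]
\end{theorem}

The closest earlier work on the polydisc is the potential theory developed in \cite{AMPS} for two variables and in \cite{MPVZ22} for three. There, the reproducing kernel is replaced by a positive kernel that is comparable to its modulus. This step is not available in the critical case. Indeed, normalized arc length on the circle $\{(r\zeta,\dots,r\zeta):\zeta\in\T\}$ is a Carleson measure for $\cH_a$ with constant one, but its energy with respect to $|K|$ grows like $\log\frac1{1-r}$. We therefore work with $\Re K$, as Arcozzi, Rochberg and Sawyer \cite{ARS08} did in the Drury--Arveson space. The new difficulty is that $\Re K$ is not a product kernel, whereas a multiplier has to satisfy estimates on every slice of the polydisc. We overcome it in Theorem \ref{thm:carleson_fact}. That result writes a finitely supported Carleson measure as a product of two weights, one of which is Carleson on every row and the other on every column.

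Section \ref{sec:prelim} fixes notation and describes $\Re K$. A maximal theorem is proved in Section \ref{sec:max}, and Carleson measures are factored in Section \ref{sec:carleson}. These two results are combined in Section \ref{sec:fact} to prove Theorem \ref{thm:fact_intro}. Section \ref{sec:interp} contains the applications. Other values of $|a|$ and two open questions are discussed in Section \ref{sec:other}.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section \ref{sec:interp}, we assume that $|a|=1$ and write $\cH=\cH_a$. Since $d\ge2$, we have $0<a_j<1$ for all $j$. Constants implied by $\lesssim$ and $\approx$ depend only on $a$.

\subsection{Norms and Carleson measures}
For $S\subset\{1,\dots,d\}$, let $K_S$ be the product of the factors of $K$ with $j\in S$, and let $\cH_S$ be the corresponding space on $\D^S$. With $A$ denoting normalized area measure, put
\[
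  \partial_S=\prod_{j\in S}\frac{\partial}{\partial z_j},\qquad
  dm_S=\prod_{j\in S}(1-|z_j|^2)^{a_j}\,dA(z_j),\qquad m=m_{\{1,\dots,d\}}.
\]
Comparing norms of monomials gives
\begin{equation}\label{eqn:norm}
  \|f\|_{\cH_S}^2\approx\sum_{B\subset S}\int_{\D^S}|\partial_Bf|^2\,dm_S .
\end{equation}
The same holds for $\ell^2$-valued functions, where $|\cdot|$ is the norm of $\ell^2$. The polynomials are multipliers and are dense. If $T$ is the complement of $S$, we write points of $\D^d$ as $(y,z)\in\D^S\times\D^T$. By \eqref{eqn:norm},
\begin{equation}\label{eqn:slices}
  \int_{\D^S}\|\partial_SF(y,\cdot)\|_{\cH_T(\ell^2)}^2\,dm_S(y)\lesssim\|F\|^2\qquad(F\in\cH(\ell^2)).
\end{equation}

The \emph{Carleson constant} $[\mu]$ of a locally finite positive measure $\mu$ on $\D^S$ is the smallest number such that $\int|f|^2d\mu\le[\mu]\|f\|^2$ for all $f\in\cH_S$. This inequality then holds for $\ell^2$-valued $f$ as well. For a complex measure $\sigma$ of compact support, let $K_S\sigma=\int K_S(\cdot,w)\,d\sigma(w)$. By duality, $[\mu]$ is also the best constant in
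\begin{equation}\label{eqn:dual}
  \|K_S(\psi\mu)\|^2\le[\mu]\int|\psi|^2\,d\mu
\end{equation}
for bounded $\psi$ of compact support. We identify finitely supported measures with functions. The \emph{energy} of a finitely supported real measure $\sigma$ on $\D^d$ is
\[
  E(\sigma)=\|K\sigma\|^2=\iint\Re K(z,w)\,d\sigma(z)\,d\sigma(w).
\]

\subsection{The real part of the kernel}
Let $z,w\in\overline{\D}^d$ with $z_j\overline{w_j}\ne1$ for all $j$. The angle $\phi_j=\arg(1-z_j\overline{w_j})^{-1}$ lies in $(-\frac\pi2,\frac\pi2)$ and has the same sign as $\Im(z_j\overline{w_j})$. We put $\chi(z,w)=1$ if $\phi_i\phi_j\le0$ for some $i\neq j$, and $\chi(z,w)=0$ otherwise.

\begin{lemma}\label{lem:angles}
If $S$ is a proper subset of $\{1,\dots,d\}$, then $|K_S|\lesssim\Re K_S$. Moreover,
\begin{equation}\label{eqn:angles}
  \Re K\approx|K|\Big(\chi+\sum_{j=1}^d\cos\phi_j\Big).
\end{equation}
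In particular, $\Re K>0$.
\end{lemma}

\begin{proof}
The argument of $K_S$ is $\sum_{j\in S}a_j\phi_j$. Its modulus is at most $\frac\pi2(1-\min_ja_j)$ if $S$ is proper. The same bound holds for the argument of $K$ if $\chi=1$. If $\chi=0$, then all $\phi_j$ have the same sign, and so
\[
  \frac{\Re K}{|K|}=\sin\Big(\sum_ja_j\big(\tfrac\pi2-|\phi_j|\big)\Big)\approx\sum_j\cos\phi_j.\qedhere
\]
\end{proof}

The next lemma is a form of Schur's test.

\begin{lemma}\label{lem:schur}
Let $\sigma\ne0$ be a finitely supported positive measure on $\D^d$, and let $u=\Re K\sigma$. Then $u>0$ and $[\sigma/u]\le2$.
\end{lemma}

\begin{proof}
Let $\nu=\sigma/u$. For real $\psi$, positivity and symmetry of $\Re K$ give
\[
  \|K(\psi\nu)\|^2=\iint\Re K(z,w)\frac{\psi(z)}{u(z)}\frac{\psi(w)}{u(w)}\,d\sigma(z)\,d\sigma(w)
  \le\int\frac{\psi^2}{u^2}\,u\,d\sigma=\int\psi^2\,d\nu .
\]
Splitting a complex $\psi$ into real and imaginary parts, we obtain \eqref{eqn:dual} with constant $2$.
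\end{proof}

\section{Majorants with positive real part}\label{sec:max}

For $r\in(0,1]^d$ and $z\in\D^d$, we write $rz=(r_1z_1,\dots,r_dz_d)$. The radial maximal function of a function $F$ on $\D^d$ is $F^*(z)=\sup_r|F(rz)|$. The proof of the following result uses the linearization method of Kolmogorov, Seliverstov and Plessner; see \cite[Chapter XIII]{Zygmund}.

\begin{proposition}\label{prop:max}
For every $F\in\cH(\ell^2)$, there exists $W\in\cH$ such that $\Re W\ge F^*$ and $\|W\|\lesssim\|F\|$.
\end{proposition}

\begin{proof}
Let $\sigma=\sum_n\sigma_n\delta_{z^n}$ be a non-zero finitely supported positive measure, and let $u=\Re K\sigma$. By Lemma \ref{lem:schur},
\begin{equation}\label{eqn:L1}
  \int|F|\,d\sigma\le\Big(\int\frac{|F|^2}{u}\,d\sigma\Big)^{1/2}\Big(\int u\,d\sigma\Big)^{1/2}\le\sqrt2\,\|F\|\,E(\sigma)^{1/2}.
\end{equation}
Let $M$ be the supremum of the energies of the measures $\sum_n\sigma_n\delta_{r^nz^n}$ over all choices of $r^n\in(0,1]^d$. Then $E(\sigma)\le M<\infty$. We claim that $M\lesssim E(\sigma)$.

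Let $\zeta\in\D$ and $0<\rho\le\rho'\le1$. Then
\begin{equation}\label{eqn:radial}
  |1-\rho\zeta|\ge\tfrac12|1-\zeta|\quad\text{and}\quad\Re(1-\rho\rho'\zeta)\le2\Re(1-\rho\zeta),
\end{equation}
the second inequality because $1-\rho'\le1-\rho\le\Re(1-\rho\zeta)$. Hence the function $A_j(\zeta)=\Re(1-\zeta)/|1-\zeta|^{1+a_j}$ satisfies
\[
  A_j(\rho\rho'\zeta)\le8\big(A_j(\rho\zeta)+A_j(\rho'\zeta)\big)\qquad(0<\rho,\rho'\le1).
\]
Note that $A_j(z_j\overline{w_j})=|1-z_j\overline{w_j}|^{-a_j}\cos\phi_j$ and that $\chi(rz,r'w)=\chi(z,w)$. Let $r_{(j)}$ be obtained from $r$ by replacing all coordinates other than the $j$th by $1$. Estimating each term of \eqref{eqn:angles} separately, we find that
\[
  \Re K(rz,r'w)\lesssim\Re K(z,w)+\sum_j\big(\Re K(r_{(j)}z,w)+\Re K(z,r'_{(j)}w)\big).
\]
We sum this inequality over pairs of points in the support of $\sigma$ and apply the Cauchy--Schwarz inequality in $\cH$. The result is $M\lesssim\sqrt{ME(\sigma)}$, which proves the claim. Applying \eqref{eqn:L1} to the displaced measures now gives
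\begin{equation}\label{eqn:L1max}
  \int F^*\,d\sigma\lesssim\|F\|\,E(\sigma)^{1/2}.
\end{equation}

Let $X\subset\D^d$ be finite, and let $W\in\cH$ have minimal norm subject to $\Re W\ge F^*$ on $X$. By the Lagrange multiplier rule, $W=K\sigma$, where $\sigma$ is a positive measure on $X$ and $\Re W=F^*$ on the support of $\sigma$. Thus \eqref{eqn:L1max} yields $\|W\|^2=\int F^*d\sigma\lesssim\|F\|\|W\|$. Since balls in $\cH$ are weakly compact, a single $W$ works for all $X$.
\end{proof}

We also need to know that maximal functions are almost increasing towards the boundary.

\begin{lemma}\label{lem:harnack}
Let $U$ be holomorphic on $\D^d$ with $\Re U>0$, and let $\omega=(\Re U)^*$. Then
\[
  \omega(w)\lesssim\omega(z)\prod_{j=1}^d\frac{|1-z_j\overline{w_j}|}{1-|w_j|}\qquad(z,w\in\D^d).
\]
\end{lemma}

\begin{proof}
Let $z,w\in\D$ and $0<\rho\le1$. Put $\delta=|1-\rho z\overline w|$ and $r=1-\delta/4$. For every positive harmonic function $u$ on $\D$, Harnack's inequality shows that
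\[
  \frac{u(\rho w)}{u(rz)}\le\frac{4|1-r\rho z\overline w|^2}{(1-r|z|)(1-\rho|w|)}
  \le\frac{25\,\delta}{1-\rho|w|}\le50\,\frac{|1-z\overline w|}{1-|w|}.
\]
Since $r$ does not depend on $u$, we can apply this in each variable in turn.
\end{proof}

\section{Factoring Carleson measures}\label{sec:carleson}

In this section, $S$ and $T$ are complementary non-empty subsets of $\{1,\dots,d\}$, and $Y\subset\D^S$ and $Z\subset\D^T$ are finite sets. Our aim is the following result.

\begin{theorem}\label{thm:carleson_fact}
Every $\nu:Y\times Z\to(0,\infty)$ can be written as $\nu=ts$, where $t$ and $s$ are positive functions such that
\[
  [t(\cdot,z)]\lesssim[\nu]^{1/2}\quad\text{and}\quad[s(y,\cdot)]\lesssim[\nu]^{1/2}\qquad(y\in Y,\ z\in Z).
\]
\end{theorem}

By Lemma \ref{lem:angles}, the kernel $\Re K$ is comparable to $|K|$ on pairs of points that are ordered in opposite ways in two of the coordinates. A measure on the diagonal has no such pairs. The idea is that a measure that is spread out along each of its rows has many of them, and that the Carleson constant of a row is governed by the scales on which that row is spread out.

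\subsection{Dyadic energies}
A dyadic arc is one of the $2^n$ half-open arcs of normalized length $2^{-n}$ in the standard partition of $\T$, where $n\ge1$. Thus no dyadic arc is longer than a half circle. The letters $I$ and $J$ denote products of dyadic arcs in $\T^S$ and $\T^T$, respectively, and $|I|^{-a}=\prod_{j\in S}|I_j|^{-a_j}$.

For $y\in\D^S$, let $P_y$ be the product of the harmonic measures of the coordinates of $y$. For a measure $\mu$ on $Y$, let $\widetilde\mu=\sum_y\mu(y)P_y$. We use the same notation for other sets of variables. Since $(1-\zeta)^{-a_j}\in H^1$, we have
\begin{equation}\label{eqn:balayage}
  K_S(y,y')=\iint K_S(\xi,\xi')\,dP_y(\xi)\,dP_{y'}(\xi'),
\end{equation}
and likewise for $K$. Define
\[
  k_S(y,y')=\sum_I|I|^{-a}P_y(I)P_{y'}(I).
\]
This kernel is symmetric and strictly positive, and it is finite because $a_j<1$ for all $j$.

\begin{lemma}\label{lem:dyadic_schur}
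Let $t,h:Y\to(0,\infty)$ and $\gamma>0$ satisfy
\[
  \sum_{y'}k_S(y,y')t(y')h(y')=\gamma h(y)\qquad(y\in Y).
\]
Then $[t]\lesssim\gamma$.
\end{lemma}

\begin{proof}
Write $I\sim I'$ if, in each coordinate, the sides of $I$ and $I'$ have the same length and are equal or adjacent. On the torus,
\[
  |K_S(\xi,\xi')|\lesssim\sum_{I\sim I'}|I|^{-a}1_I(\xi)1_{I'}(\xi').
\]
Let $\psi:Y\to\C$ and $\mu=|\psi|t$. By \eqref{eqn:balayage}, the inequality $2\widetilde\mu(I)\widetilde\mu(I')\le\widetilde\mu(I)^2+\widetilde\mu(I')^2$ and Schur's test,
\[
  \|K_S(\psi t)\|^2\lesssim\sum_I|I|^{-a}\widetilde\mu(I)^2=\sum_{y,y'}k_S(y,y')\mu(y)\mu(y')\le\gamma\sum_y|\psi(y)|^2t(y).
\]
Now use \eqref{eqn:dual}.
\end{proof}

Fix $j\in S$ and $i\in T$. Let $I^-$ and $I^+$ be the two halves of $I$ obtained by bisecting its $j$th side. Let $\ch_n(I)$ be the family of $2^n$ slabs obtained after $n$ rounds of such bisections. For a positive measure $\mu$ on $\T^S$, put
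\[
  \mu^\flat(I)=\min\big(\mu(I^-),\mu(I^+)\big).
\]
We make the same definitions in $\T^T$ with the $i$th side. The next lemma is a lower bound for the energy in terms of the spreading of the rows.

\begin{lemma}\label{lem:flat}
Let $\sigma$ be a positive measure on $Y\times Z$, and let $\sigma_z=\sum_y\sigma(y,z)P_y$. Then
\[
  \sum_{I,J}|I|^{-a}|J|^{-a}\Big(\sum_zP_z(J)\,\sigma_z^\flat(I)\Big)^2\lesssim E(\sigma).
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of all pairs $((\xi,\zeta),(\xi',\zeta'))$ of points in $\T^S\times\T^T$ such that $\Im(\xi_j\overline{\xi'_j})\Im(\zeta_i\overline{\zeta'_i})\le0$. The function $\Im(\xi_j\overline{\xi'_j})$ is non-negative on one of the sets $I^-\times I^+$ and $I^+\times I^-$, and it is non-positive on the other. Hence, for given $\zeta$ and $\zeta'$, one of these two sets is contained in the corresponding section of $\Gamma$. Both sets have $(\sigma_z\times\sigma_{z'})$-measure at least $\sigma_z^\flat(I)\sigma_{z'}^\flat(I)$. We integrate over $J\times J$ with respect to $P_z\times P_{z'}$ and sum over $z$ and $z'$. With $R=I\times J$, this gives
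\[
  \Big(\sum_zP_z(J)\,\sigma_z^\flat(I)\Big)^2\le(\widetilde\sigma\times\widetilde\sigma)\big(\Gamma\cap(R\times R)\big).
\]
Summing a geometric series in each coordinate shows that $\sum_R|R|^{-a}1_{R\times R}\lesssim|K|$ almost everywhere on $\T^d\times\T^d$. By Lemma \ref{lem:angles}, we have $|K|\lesssim\Re K$ almost everywhere on $\Gamma$, and $\Re K\ge0$ almost everywhere off $\Gamma$. Therefore the sum in the statement is at most a constant times $\iint\Re K\,d\widetilde\sigma\,d\widetilde\sigma$. This integral equals $E(\sigma)$ by \eqref{eqn:balayage}.
\end{proof}

\subsection{The factorization}

\begin{proof}[Proof of Theorem \ref{thm:carleson_fact}]
We let $k_S$ and $k_T$ act on functions on $Y\times Z$ in the first and second variable, respectively. The operator $g\mapsto k_T(\sqrt\nu\,k_S(\sqrt\nu\,g))$ has strictly positive matrix entries. By the Perron--Frobenius theorem, there are $\gamma>0$ and strictly positive functions $g$ and $h$ such that
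\[
  k_S(\sqrt\nu\,g)=\gamma h,\qquad k_T(\sqrt\nu\,h)=\gamma g,\qquad\sum_{Y\times Z}\sqrt\nu\,gh=1.
\]
Put $t=\sqrt\nu\,g/h$ and $s=\sqrt\nu\,h/g$. Then $\nu=ts$, and Lemma \ref{lem:dyadic_schur} shows that $[t(\cdot,z)]\lesssim\gamma$ and $[s(y,\cdot)]\lesssim\gamma$. It remains to prove that $\gamma^2\lesssim[\nu]$.

To this end, define
\[
  \tau=\sqrt\nu\,g,\qquad\kappa=\sqrt\nu\,h,\qquad\sigma=\nu^{3/4}\sqrt{gh}=\tau\sqrt s=\kappa\sqrt t .
\]
Since $\sum\sigma^2/\nu=1$, we have $E(\sigma)\le[\nu]$ by \eqref{eqn:dual}. So it suffices to show that
\begin{equation}\label{eqn:goal}
  \gamma^2\lesssim E(\sigma).
\end{equation}
Let $\tau_z$ and $\sigma_z$ be the measures on $\T^S$ obtained from the rows of $\tau$ and $\sigma$ as in Lemma \ref{lem:flat}. Similarly, let $\kappa^y=\sum_z\kappa(y,z)P_z$ and $\sigma^y=\sum_z\sigma(y,z)P_z$. The eigenvalue equations show that
\[
  \mathbb P(y,z,I,J)=\gamma^{-2}\sqrt{\nu(y,z)}\;|I|^{-a}P_y(I)\tau_z(I)\;|J|^{-a}P_z(J)\kappa^y(J)
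\]
defines a probability distribution, and that
\begin{equation}\label{eqn:marginals}
  \mathbb P(z,I)=\gamma^{-1}|I|^{-a}\tau_z(I)^2,\qquad
  \mathbb P(y\mid z,I)=\frac{\tau(y,z)P_y(I)}{\tau_z(I)}.
\end{equation}
Let $\eta=\frac18$, and choose $N\in\mathbb N$ with $4\eta^{-2}2^{-N\min_la_l}\le\eta$. We discard two events.

The first event is that $\tau_z(I')>\frac\eta2\tau_z(I)$ for some $I'\in\ch_N(I)$. For $I'\in\ch_N(I)$ we have $|I|^{-a}=2^{-Na_j}|I'|^{-a}$, and $I'$ determines $I$. By \eqref{eqn:marginals}, the probability of this event is at most
\[
  \frac4{\eta^2\gamma}\sum_{z,I}|I|^{-a}\sum_{I'\in\ch_N(I)}\tau_z(I')^2\le\frac{4}{\eta^2}2^{-Na_j}\le\eta .
\]

The second event is that $\mu(I)<\eta\,\tau_z(I)$, where
\[
  \mu=\mu_{y,z}=\sum_{y':\,s(y',z)\ge s(y,z)}\tau(y',z)P_{y'}.
\]
To estimate its probability, fix $z$ and $I$. Among those $y$ for which the event occurs, if there are any, let $y_0$ minimize $s(y,z)$. All of them lie in the set $\{y':s(y',z)\ge s(y_0,z)\}$. By \eqref{eqn:marginals}, this set has conditional probability $\mu_{y_0,z}(I)/\tau_z(I)<\eta$. Hence the second event also has probability at most $\eta$.

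Suppose that neither event occurs. Put $I_0=I$, and let $I_{n+1}$ be a half of $I_n$ with the larger $\mu$-measure. Since $\mu\le\tau_z$,
\[
  \sum_{n<N}\mu^\flat(I_n)=\mu(I)-\mu(I_N)\ge\tfrac\eta2\,\tau_z(I).
\]
Moreover, $\sigma=\tau\sqrt s$ implies that $\sigma_z\ge\sqrt{s(y,z)}\,\mu$. Therefore
\begin{equation}\label{eqn:row}
  b_z(I):=\sum_{n<N}\ \sum_{I'\in\ch_n(I)}\sigma_z^\flat(I')\ge\tfrac\eta2\sqrt{s(y,z)}\,\tau_z(I).
\end{equation}
We now exchange the roles of $S$ and $T$ and use $\sigma=\kappa\sqrt t$. Outside of another event of probability at most $2\eta$, we obtain
\begin{equation}\label{eqn:column}
  b^y(J):=\sum_{n<N}\ \sum_{J'\in\ch_n(J)}(\sigma^y)^\flat(J')\ge\tfrac\eta2\sqrt{t(y,z)}\,\kappa^y(J).
\end{equation}

Thus \eqref{eqn:row} and \eqref{eqn:column} hold together with probability at least $\frac12$. When they do, we have $\sqrt{\nu(y,z)}\,\tau_z(I)\kappa^y(J)\le4\eta^{-2}b_z(I)b^y(J)$. Inserting this into the definition of $\mathbb P$, we conclude that
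\begin{equation}\label{eqn:mixed}
  \frac{\gamma^2}2\le\frac4{\eta^2}\sum_{I,J}|I|^{-a}|J|^{-a}\Big(\sum_zP_z(J)b_z(I)\Big)\Big(\sum_yP_y(I)b^y(J)\Big).
\end{equation}
The sum defining $b_z(I)$ has fewer than $2^N$ terms. Each $I'$ occurs in it for at most $N$ rectangles $I$, and these satisfy $|I|^{-a}\le|I'|^{-a}$. Hence Lemma \ref{lem:flat} gives
\[
  \sum_{I,J}|I|^{-a}|J|^{-a}\Big(\sum_zP_z(J)b_z(I)\Big)^2\lesssim N2^NE(\sigma).
\]
By symmetry, the other factor in \eqref{eqn:mixed} obeys the same estimate. Since $N$ depends only on $a$, the Cauchy--Schwarz inequality now yields \eqref{eqn:goal}.
\end{proof}

We will use the theorem through the following inequality.

\begin{corollary}\label{cor:bilinear}
Let $\nu:Y\times Z\to[0,\infty)$, $g_y\in\cH_T(\ell^2)$ and $h_z\in\cH_S(\ell^2)$. Then
\[
  \sum_{y,z}\sqrt{\nu(y,z)}\,|g_y(z)|\,|h_z(y)|\lesssim[\nu]^{1/2}\Big(\sum_y\|g_y\|^2\Big)^{1/2}\Big(\sum_z\|h_z\|^2\Big)^{1/2}.
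\]
This remains true if $T=\emptyset$, in which case $Z$ is a single point and $\cH_T=\C$.
\end{corollary}

\begin{proof}
If $T=\emptyset$, this is the Cauchy--Schwarz inequality. Otherwise, we may assume by continuity that $\nu>0$. With $\nu=ts$ as in Theorem \ref{thm:carleson_fact}, the left-hand side is at most $(\sum s|g_y(z)|^2)^{1/2}(\sum t|h_z(y)|^2)^{1/2}$, and the result follows.
\end{proof}

\section{Factoring functions}\label{sec:fact}

The goal of this section is Theorem \ref{thm:fact_intro}. We will construct a function $W$ that is so large that it dominates the derivatives of $F$, and also its own derivatives, in the following sense.

\begin{definition}
Let $G:\D^d\to\ell^2$ be holomorphic, and let $\omega$ be a positive continuous function on $\D^d$. We say that $\omega$ \emph{controls $G$ with constant $C$} if
\[
  \int_{\D^S}|h(y)|^2\,\frac{|\partial_SG(y,z)|^2}{\omega(y,z)^2}\,dm_S(y)\le C\|h\|^2\qquad(h\in\cH_S)
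\]
for every non-empty $S\subset\{1,\dots,d\}$ and every choice $z$ of the remaining coordinates.
\end{definition}

Let
\[
  \cP=\{U\in\cH:\|U\|\le2,\ \Re U\ge1\}.
\]
This set is convex, and it is compact in the topology of locally uniform convergence.

\subsection{Construction of the denominator}
The next two arguments follow the pattern of the factorization theorems of Maurey and Rubio de Francia; see \cite[Chapter VI]{GR85}.

\begin{proposition}\label{prop:control}
There is a constant $C_1$ such that every $G\in\cH(\ell^2)$ with $\|G\|\le3$ is controlled with constant $C_1$ by $\Re U$ for some $U\in\cP$.
\end{proposition}

\begin{proof}
It suffices to treat one set $S$, since we may average the resulting functions $U$. Let $T$ be the complement of $S$. For $z\in\D^T$, for $h$ in the unit ball of $\cH_S$ and for compact $L\subset\D^S$, the function
\[
  U\mapsto\int_L|h(y)|^2\,\frac{|\partial_SG(y,z)|^2}{(\Re U(y,z))^2}\,dm_S(y)
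\]
is convex and continuous on $\cP$. We need a point of $\cP$ at which all of these functions are $\lesssim1$. By the minimax theorem in the form \cite[Theorem 1]{Fan57}, it suffices to find such a point for each finite convex combination of them.

We may assume that the same $L$ occurs in all terms of the combination. Collecting the terms with the same $z$, we obtain a finite set $Z$ and functions $h_z\in\cH_S(\ell^2)$ with $\sum_z\|h_z\|^2\le1$. Next, we replace the integral over $L$ by a Riemann sum with a finite set of nodes $Y$ and weights $m_y$. The error is uniformly small on $\cP$ by equicontinuity. Put $g_y=\sqrt{m_y}\,\partial_SG(y,\cdot)$. If the Riemann sum is fine enough, then $\sum_y\|g_y\|^2\lesssim1$ by \eqref{eqn:slices}. With $q(y,z)=|g_y(z)|^2|h_z(y)|^2$, our task is therefore to find $U\in\cP$ such that
\begin{equation}\label{eqn:finite}
  \sum_{Y\times Z}\frac{q}{(\Re U)^2}\lesssim1 .
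\end{equation}

We may assume that $X=\{q>0\}$ is not empty. Consider the functional
\[
  V\mapsto\|V\|^2+\sum_X\frac q{(\Re V)^2}
\]
on the set of all $V\in\cH$ with $\Re V>0$ on $X$. Its sublevel sets are weakly compact, so it has a minimizer $V$. Let $u=\Re V$. The vanishing of the first variation means that $V=K\sigma$, where $\sigma=q/u^3$ on $X$. By Lemma \ref{lem:schur}, we have $u>0$ on $\D^d$, and $\nu=q/u^4$ satisfies $[\nu]\le2$. Corollary \ref{cor:bilinear} now shows that
\[
  \|V\|^2=\sum_Xu\sigma=\sum_X\frac q{u^2}=\sum_X\sqrt\nu\sqrt q\lesssim1 .
\]
Hence $U=1+V/\|V\|$ belongs to $\cP$ and satisfies \eqref{eqn:finite}.
\end{proof}

\begin{proposition}\label{prop:fixed}
Let $F\in\cH(\ell^2)$ with $\|F\|\le1$. Then there are $U,W\in\cP$ such that $\omega=(\Re U)^*$ controls the vector-valued function $(F,W)$ with constant $C_1$, and such that $\omega+|F|\lesssim\Re W$.
\end{proposition}

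\begin{proof}
By Proposition \ref{prop:max}, there is $c>0$ such that for each $G\in\cH(\ell^2)$ with $\|G\|\le3$, some $W'\in\cP$ satisfies $\Re W'\ge c\,G^*$. For $(U,W)\in\cP\times\cP$, let $\Theta(U,W)$ be the set of all $(U',W')\in\cP\times\cP$ such that
\begin{itemize}
\item $\Re U'$ controls $(F,W)$ with constant $C_1$, and
\item $\Re W'\ge c\,(F,U)^*$.
\end{itemize}
This set is not empty by Proposition \ref{prop:control}, and it is convex because $x\mapsto x^{-2}$ is convex. The graph of $\Theta$ is closed: the first condition passes to locally uniform limits by Fatou's lemma, and the second is a family of pointwise inequalities.

The Kakutani--Fan--Glicksberg theorem \cite{Fan52} says that a set-valued self-map of a compact convex subset of a locally convex space has a fixed point if it has non-empty convex values and closed graph. So there is a pair with $(U,W)\in\Theta(U,W)$. Since $\Re U\le\omega\le U^*$, this pair has the required properties.
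\end{proof}

\subsection{Multiplier estimates}
To differentiate $F/W$, we have to estimate products of derivatives. This requires a weighted form of the Carleson embedding, but only for proper subsets of the variables.

\begin{lemma}\label{lem:weighted}
Let $S$ be a non-empty proper subset of $\{1,\dots,d\}$, and let $\mu$ be a measure on $\D^S$ with $[\mu]\lesssim1$. Let $v$ be a positive continuous function on $\D^S$ such that
\begin{equation}\label{eqn:v}
  v(z)\lesssim v(w)\prod_{j\in S}\Big(\frac{|1-z_j\overline{w_j}|}{1-|w_j|}\Big)^d\qquad(z,w\in\D^S).
\end{equation}
Then every holomorphic $f:\D^S\to\ell^2$ satisfies
\[
  \int|f|^2v^2\,d\mu\lesssim\sum_{B\subset S}\int|\partial_Bf|^2v^2\,dm_S .
\]
\end{lemma}

\begin{proof}
We may assume that $\psi=v\sum_B|\partial_Bf|$ belongs to $L^2(m_S)$. Let $n=d+2$. Taking $z=0$ in \eqref{eqn:v}, we see that each $\partial_Bf$ is integrable with respect to $\prod_j(1-|w_j|)^n\,dA(w_j)$. We may therefore apply in each variable the formula
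\[
  f(z)=\int_\D\frac{\big((n+1)f(w)+wf'(w)\big)(1-|w|^2)^n}{(1-z\overline w)^{n+1}}\,dA(w),
\]
which is checked on monomials. Together with \eqref{eqn:v}, it gives $|f|v\lesssim Q\psi$, where
\[
  Q\psi(z)=\int\psi(w)\prod_{j\in S}\frac{(1-|w_j|)^{2-a_j}}{|1-z_j\overline{w_j}|^3}\,dm_S(w).
\]
We have the standard estimate
\[
  \int_\D\frac{(1-|w|)^{4-a_j}}{|1-z\overline w|^3|1-z'\overline w|^3}\,dA(w)\lesssim\frac1{|1-z\overline{z'}|^{a_j}};
\]
see \cite[Lemma 2.5]{OF96}. Hence the kernel of $QQ^*$ is at most a constant times $|K_S|$, and $|K_S|\lesssim\Re K_S$ by Lemma \ref{lem:angles}. For bounded $g\ge0$ of compact support, \eqref{eqn:dual} then shows that
\[
  \|Q^*g\|_{L^2(m_S)}^2\lesssim\|K_S(g\mu)\|^2\lesssim\int g^2\,d\mu .
\]
Thus $Q$ is bounded from $L^2(m_S)$ to $L^2(\mu)$.
\end{proof}

\begin{lemma}\label{lem:products}
Let $U\in\cP$, and suppose that $\omega=(\Re U)^*$ controls $G$ with constant $C_1$. Let $B_0,B_1,\dots,B_r$ be pairwise disjoint subsets of $\{1,\dots,d\}$, all of which are non-empty except possibly $B_0$. Then
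\[
  \int_{\D^d}|\partial_{B_0}h|^2\prod_{l=1}^r\frac{|\partial_{B_l}G|^2}{\omega^2}\,dm\lesssim\|h\|^2\qquad(h\in\cH).
\]
\end{lemma}

\begin{proof}
We use induction on $r$. The case $r=0$ follows from \eqref{eqn:norm}. Let $r\ge1$ and $S=B_r$, and freeze the variables outside of $S$. Put
\[
  f=\partial_{B_0}h\cdot\partial_{B_1}G\otimes\dots\otimes\partial_{B_{r-1}}G,\qquad
  d\mu=\frac{|\partial_SG|^2}{\omega^2}\,dm_S,\qquad v=\omega^{1-r}.
\]
Then $[\mu]\le C_1$. If $r\ge2$, then $S$ is a proper subset and $v$ satisfies \eqref{eqn:v} by Lemma \ref{lem:harnack}, so Lemma \ref{lem:weighted} applies. If $r=1$, then $v=1$, and the conclusion of that lemma holds by \eqref{eqn:norm} for every $S$. After integrating in the frozen variables, we find that the integral in the statement is at most a constant times
\[
  \sum_{B\subset S}\int_{\D^d}|\partial_Bf|^2\,\omega^{-2(r-1)}\,dm .
\]
The product rule distributes the elements of $B$ among the sets $B_0,\dots,B_{r-1}$, which remain pairwise disjoint. Each resulting term is covered by the inductive hypothesis.
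\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fact_intro}]
By homogeneity, we may assume that $\|F\|=1$. Apply Proposition \ref{prop:fixed} to $F_1=2^{-1/2}(F,1)$. We obtain $W\in\cP$ and a weight $\omega$ that controls $G=(F_1,W)$ and satisfies $\omega+|F_1|\lesssim|W|$.

Let $h\in\cH$ and $S\subset\{1,\dots,d\}$. Then $\partial_S(hF_1/W)$ is a linear combination of terms
\[
  \partial_{B_0}h\cdot\frac{\partial_{B_1}F_1}{W}\cdot\frac{\partial_{B_2}W}{W}\cdots\frac{\partial_{B_r}W}{W},
\]
where $S$ is the disjoint union of $B_0,\dots,B_r$, and only $B_0$ and $B_1$ may be empty. If $B_1=\emptyset$, then the second factor is bounded. Every other quotient is at most a constant times $|\partial_{B_l}G|/\omega$ in modulus. By Lemma \ref{lem:products} and \eqref{eqn:norm}, it follows that $\|hF_1/W\|\lesssim\|h\|$. Hence $\Phi=F/W$ and $1/W$ are multipliers of norm $\lesssim1$.
\end{proof}

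\section{Interpolation}\label{sec:interp}

The passage from factorization to interpolation is a duality argument that goes back to Sarason. See \cite{DH11} for a general version.

\begin{theorem}\label{thm:tangential}
Let $\lambda_i\in\D^d$, $\alpha_i\in\ell^2$ and $\beta_i\in\C$, where $i$ runs through an arbitrary index set and the points may be repeated. Suppose that
\begin{equation}\label{eqn:tangential}
  \big[\big(\la\alpha_j,\alpha_i\ra-\beta_i\overline{\beta_j}\big)K(\lambda_i,\lambda_j)\big]_{i,j}\ge0 .
\end{equation}
Then there is a column multiplier $\Phi$ of norm $\lesssim1$ such that $\la\Phi(\lambda_i),\alpha_i\ra=\beta_i$ for all $i$.
\end{theorem}

Theorem \ref{thm:pick_intro} is the case where all $\alpha_i$ are equal to the first basis vector. If we let $\lambda$ run through $\D^d$ and take $\alpha_\lambda=(\overline{\varphi_n(\lambda)})_n$ and $\beta_\lambda=\delta>0$, we obtain the Toeplitz corona theorem up to a constant.

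\begin{proof}
The column multipliers form a weak-$*$ closed space of operators from $\cH$ to $\cH(\ell^2)$. By compactness, we may assume that the index set is finite. Given scalars $c_i$, consider the weak-$*$ continuous functional
\[
  L(\Phi)=\sum_ic_i\la\Phi(\lambda_i),\alpha_i\ra
\]
on this space. By the Hahn--Banach theorem, it suffices to show that $|\sum_ic_i\beta_i|\lesssim\|L\|$.

Let $\eps>0$. Trace class duality yields $f_n\in\cH$ and $G_n\in\cH(\ell^2)$ with $\sum_n\|f_n\|^2=1$ and $\sum_n\|G_n\|^2\le(\|L\|+\eps)^2$ such that $L(\Phi)=\sum_n\la\Phi f_n,G_n\ra$. We factor $f_n=\psi_nW$ by Theorem \ref{thm:fact_intro}. Then
\[
  L(\Phi)=\la\Phi W,G\ra,\quad\text{where}\quad G=\sum_n(M_{\psi_n}^*\otimes I)G_n\quad\text{and}\quad\|G\|\lesssim\|L\|+\eps .
\]
Put $x_i=\overline{c_i/W(\lambda_i)}$. Then we also have $L(\Phi)=\la\Phi W,\sum_ix_iK(\cdot,\lambda_i)\otimes\alpha_i\ra$. Since $1/W$ is a multiplier, the functions $\Phi W$ include all $\ell^2$-valued polynomials. Hence $G=\sum_ix_iK(\cdot,\lambda_i)\otimes\alpha_i$. The hypothesis \eqref{eqn:tangential} says that $g=\sum_ix_i\overline{\beta_i}K(\cdot,\lambda_i)$ satisfies $\|g\|\le\|G\|$. Therefore
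\[
  \Big|\sum_ic_i\beta_i\Big|=|\la W,g\ra|\le2\|G\|\lesssim\|L\|+\eps .\qedhere
\]
\end{proof}

The remaining results need the fact that bounded columns are bounded rows. The argument is the usual one; compare \cite{AHMR21} and the description of multipliers in \cite{AMPS}.

\begin{lemma}\label{lem:row}
Let $\Phi=(\varphi_n)$ and $\Psi=(\psi_n)$ be column multipliers, and let $\rho_n$ be multipliers of norm at most one. Then $\sum_n\varphi_n\rho_n\psi_n$ is a multiplier of norm $\lesssim\|\Phi\|\|\Psi\|$.
\end{lemma}

\begin{proof}
Assume that $\|\Phi\|\le1$. Restricting the positive kernel $(I-\Phi(z)\Phi(w)^*)K(z,w)$, we see that $|\Phi|\le1$ and that every slice $\Phi(\cdot,z)$ is a contractive column multiplier of the corresponding space $\cH_S$. For $h\in\cH_S$,
\[
  h\,\partial_S\Phi=\partial_S(h\Phi)-\sum_{B\subsetneq S}\partial_B\Phi\,\partial_{S\setminus B}h .
\]
Induction on the size of $S$, together with \eqref{eqn:norm}, shows that the function $1$ controls $\Phi$ with a constant $\lesssim1$.

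Now let $H=(h_n)\in\cH(\ell^2)$. Then
\[
  \Big|\partial_S\sum_n\varphi_nh_n\Big|\le\sum_{B\subset S}|\partial_B\Phi|\,|\partial_{S\setminus B}H| .
\]
Applying the Carleson inequality in the variables $B$ and then \eqref{eqn:norm}, we obtain $\|\sum_n\varphi_nh_n\|\lesssim\|H\|$. It remains to take $h_n=\rho_n\psi_nh$ for $h\in\cH$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
Let $0\neq f\in\cH$, and write $f=\varphi W$ as in Theorem \ref{thm:fact_intro}. Then $f=\varphi/(1/W)$, and $f$ and $\varphi$ have the same divisor. Since the multipliers form an algebra, (a) follows.

A closed multiplier invariant subspace that contains $f$ also contains $\varphi=(1/W)f$. One that contains $\varphi$ also contains $\varphi\cH$, and hence $f$. Moreover, if two such subspaces contain non-zero multipliers, then both contain their product. This proves (b).

For (c), write $f_n=\varphi_nW_1$ and $g_n=\psi_nW_2$. By Lemma \ref{lem:row}, we may take $f=W_1$ and $g=W_2\sum_n\varphi_n\psi_n$.
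\end{proof}

With these results in place, interpolating sequences can be handled by the method of \cite{AHMR19}.

\begin{proof}[Proof of Theorem \ref{thm:IS_intro}]
The two conditions are necessary in every reproducing kernel Hilbert space; see \cite[Chapter 9]{AM02}. Suppose that they hold. By the second condition, the normalized kernels at the points $\lambda_n$ form a Bessel sequence. By the Feichtinger conjecture, which follows from the theorem of Marcus, Spielman and Srivastava \cite{MSS15}, a Bessel sequence of unit vectors is a finite union of Riesz sequences. Let $\Lambda_1,\dots,\Lambda_p$ be the corresponding partition of the points.

Fix $l$, and let $\{e_\mu\}$ be the standard basis of $\ell^2(\Lambda_l)$. Consider the data $(\lambda,e_\mu,\eps\delta_{\lambda\mu})$, indexed by $\lambda,\mu\in\Lambda_l$. They satisfy \eqref{eqn:tangential} if $\eps^2$ is the ratio of the lower to the upper Riesz bound. Theorem \ref{thm:tangential} thus gives a column multiplier $(\theta_\mu)_{\mu\in\Lambda_l}$ with $\theta_\mu(\lambda)=\delta_{\lambda\mu}$ for $\lambda\in\Lambda_l$. By Lemma \ref{lem:row}, the function $\sum_\mu\beta_\mu\theta_\mu^2$ is a multiplier for every bounded family $(\beta_\mu)$. Hence $\Lambda_l$ is interpolating.

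By the first condition and Theorem \ref{thm:pick_intro}, for distinct points $\lambda$ and $\mu$ of the sequence there are uniformly bounded multipliers $\rho_{\lambda\mu}$ with $\rho_{\lambda\mu}(\lambda)=0$ and $\rho_{\lambda\mu}(\mu)=1$. Let $l\ne l'$. Two applications of Lemma \ref{lem:row} show that
\[
  \sum_{\lambda\in\Lambda_l}\theta_\lambda^2\Big(1-\sum_{\mu\in\Lambda_{l'}}\theta_\mu^2\rho_{\lambda\mu}\Big)
\]
is a multiplier. It equals $1$ on $\Lambda_l$ and $0$ on $\Lambda_{l'}$. Taking the product over all $l'\ne l$, we obtain a multiplier that equals $1$ on $\Lambda_l$ and vanishes on the rest of the sequence. Therefore the union of the sets $\Lambda_l$ is interpolating.
\end{proof}

\section{Other exponents}\label{sec:other}

We now drop the assumption $|a|=1$. The first observation is that our results cannot be extended to larger spaces in the scale.

\begin{proposition}\label{prop:sharp}
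If $|a|>1$, then the conclusions of Theorem \ref{thm:pick_intro} and Corollary \ref{cor:intro}\,(a) fail.
\end{proposition}

\begin{proof}
The restriction of $\cH_a$ to the diagonal is a standard weighted Bergman space. Such a space has zero sets that violate the Blaschke condition; see \cite{Horowitz74}. Hence there are $f\in\cH_a$ with $f(0)=1$ and a non-Blaschke sequence $\{\zeta_n\}$ in $\D$ such that $f$ vanishes at the points $\lambda_n=(\zeta_n,\dots,\zeta_n)$. Every bounded holomorphic function that vanishes at these points also vanishes at $0$. In particular, $f$ is not a quotient of multipliers with a zero-free denominator.

If $g=x_0+\sum_nx_nK(\cdot,\lambda_n)$ is a finite sum, then $|x_0|=|\la g,f\ra|\le\|f\|\|g\|$. This says that all Pick matrices for the values $1/\|f\|$ at $0$ and $0$ at the points $\lambda_n$ are positive semi-definite. Uniformly bounded solutions of these finite problems would have a subsequence converging to a bounded solution of the infinite problem, which is impossible.
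\end{proof}

\begin{remark}\label{rem:subcritical}
If $|a|<1$, then $|K|\lesssim\Re K$ everywhere. This inequality replaces \eqref{eqn:angles} in the proof of Lemma \ref{lem:flat}. In the proof of Proposition \ref{prop:max}, the bound $M\lesssim E(\sigma)$ then follows at once from the first inequality in \eqref{eqn:radial}. No other changes are needed. Thus the answer to the Pick question is positive exactly when $|a|\le1$.
\end{remark}

\begin{remark}\label{rem:notpick}
No equivalent norm on $\cH_a$ that is invariant under the action of $\T^d$ has a complete Pick kernel. Indeed, suppose that $k$ is such a kernel, scaled so that $k(\cdot,0)=1$. By the McCullough--Quiggin theorem \cite[Chapter 7]{AM02}, we have $1-1/k=\sum_{n\ne0}b_nz^n\overline w^n$ with $b_n\ge0$ and $\sum_nb_n\le1$. But $k(z,z)$ is unbounded on each coordinate axis, so the coefficients belonging to each axis already have sum $1$. This is impossible for $d\ge2$.
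\end{remark}

Our proof of Theorem \ref{thm:fact_intro} produces a scalar denominator, and so it applies to columns only.

\begin{question}
Does Theorem \ref{thm:pick_intro} hold for matrix-valued targets, with a constant that is independent of the size of the matrices?
\end{question}

Costea, Sawyer and Wick \cite{CSW11} proved the corona theorem for the multipliers of the Drury--Arveson space. In a critical space on the polydisc, Theorem \ref{thm:tangential} reduces the corona problem to solving $\sum_n\varphi_nh_n=h$ in $\cH_a$ for every $h\in\cH_a$. We have not been able to do this.

\begin{question}
Does the corona theorem hold for $\Mult(\cH_a)$ if $|a|=1$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AM02} J. Agler and J. E. M\textsuperscript{c}Carthy, \emph{Pick interpolation and Hilbert function spaces}, Graduate Studies in Mathematics, vol. 44, Amer. Math. Soc., Providence, RI, 2002.

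\bibitem{AHMR17} A. Aleman, M. Hartz, J. E. M\textsuperscript{c}Carthy, and S. Richter, \emph{The Smirnov class for spaces with the complete Pick property}, J. Lond. Math. Soc. (2) \textbf{96} (2017), 228--242.

\bibitem{AHMR19} \bysame, \emph{Interpolating sequences in spaces with the complete Pick property}, Int. Math. Res. Not. IMRN (2019), 3832--3854.

\bibitem{AHMR21} \bysame, \emph{Weak products of complete Pick spaces}, Indiana Univ. Math. J. \textbf{70} (2021), 325--352.

\bibitem{AMPS} N. Arcozzi, P. Mozolyako, K.-M. Perfekt, and G. Sarfatti, \emph{Bi-parameter potential theory and Carleson measures for the Dirichlet space on the bidisc}, Discrete Anal. (2023), arXiv:1811.04990.

\bibitem{ARS08} N. Arcozzi, R. Rochberg, and E. Sawyer, \emph{Carleson measures for the Drury--Arveson Hardy space and other Besov--Sobolev spaces on complex balls}, Adv. Math. \textbf{218} (2008), 1107--1180.

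\bibitem{BCL87} B. Berndtsson, S.-Y. A. Chang, and K.-C. Lin, \emph{Interpolating sequences in the polydisc}, Trans. Amer. Math. Soc. \textbf{302} (1987), 161--169.

\bibitem{CSW11} \c{S}. Costea, E. T. Sawyer, and B. D. Wick, \emph{The corona theorem for the Drury--Arveson Hardy space and other holomorphic Besov--Sobolev spaces on the unit ball in $\mathbb C^n$}, Anal. PDE \textbf{4} (2011), 499--550.

\bibitem{DH11} K. R. Davidson and R. Hamilton, \emph{Nevanlinna--Pick interpolation and factorization of linear functionals}, Integral Equations Operator Theory \textbf{70} (2011), 125--149.

\bibitem{Fan52} K. Fan, \emph{Fixed-point and minimax theorems in locally convex topological linear spaces}, Proc. Nat. Acad. Sci. U.S.A. \textbf{38} (1952), 121--126.

\bibitem{Fan57} \bysame, \emph{Existence theorems and extreme solutions for inequalities concerning convex functions or linear transformations}, Math. Z. \textbf{68} (1957), 205--216.

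\bibitem{GR85} J. Garc\'ia-Cuerva and J. L. Rubio de Francia, \emph{Weighted norm inequalities and related topics}, North-Holland, Amsterdam, 1985.

\bibitem{Hartz23} M. Hartz, \emph{Every complete Pick space satisfies the column-row property}, Acta Math. \textbf{231} (2023), 345--386.

\bibitem{Horowitz74} C. Horowitz, \emph{Zeros of functions in the Bergman spaces}, Duke Math. J. \textbf{41} (1974), 693--710.

\bibitem{JM19} M. T. Jury and R. T. W. Martin, \emph{Factorization in weak products of complete Pick spaces}, Bull. Lond. Math. Soc. \textbf{51} (2019), 223--229.

\bibitem{MSS15} A. W. Marcus, D. A. Spielman, and N. Srivastava, \emph{Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. (2) \textbf{182} (2015), 327--350.

\bibitem{MPVZ22} P. Mozolyako, G. Psaromiligkos, A. Volberg, and P. Zorin-Kranich, \emph{Carleson embedding on the tri-tree and on the tri-disc}, Rev. Mat. Iberoam. \textbf{38} (2022), 2069--2116.

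\bibitem{OF96} J. M. Ortega and J. F\`abrega, \emph{Pointwise multipliers and corona type decomposition in BMOA}, Ann. Inst. Fourier (Grenoble) \textbf{46} (1996), 111--137.

\bibitem{RS88} S. Richter and A. Shields, \emph{Bounded analytic functions in the Dirichlet space}, Math. Z. \textbf{198} (1988), 151--159.

\bibitem{Rudin69} W. Rudin, \emph{Function theory in polydiscs}, W. A. Benjamin, New York, 1969.

\bibitem{Zygmund} A. Zygmund, \emph{Trigonometric series}, 2nd ed., Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
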